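\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxruled,noend,noline]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\epsf}{\eps_f}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\sw}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\Smooth}{\textnormal{\texttt{Smooth}}}
\newcommand{\ApproxDist}{\textnormal{\texttt{ApproxDist}}}

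\title{Optimal Nonadaptive Approximation of the Distance to Monotonicity of Boolean Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $1\le k\le\sqrt n$, we give a nonadaptive algorithm that approximates the distance to monotonicity of a function $f\colon\cube\to\{0,1\}$ within a factor of $O(\sqrt n/k)$ using $2^{O(k)}\poly(n,1/\alpha)$ queries, where $\alpha$ is a lower bound on the distance. With polynomially many queries, the ratio is $O(\sqrt n/\log n)$. This improves the ratio $O(\sqrt{n\log n})$ of Pallavoor, Raskhodnikova, and Waingarten, as well as the ratio $O(\sqrt n)$ known for adaptive algorithms, and it is optimal for nonadaptive algorithms up to a constant factor.

The same method estimates the distance to within any additive constant using $2^{O(n^{1/4}\log n)}$ nonadaptive queries. The best previous bound was $2^{\widetilde O(\sqrt n)}$. Ours matches the $2^{\Omega(n^{1/4})}$ lower bound of Chen, De, Li, Nadimpalli, and Servedio (SODA, 2024) up to the logarithmic factor in the exponent. Both query bounds also hold for unateness. The algorithms simulate accelerated gradient descent locally, and the analysis uses a new directed isoperimetric inequality.
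\end{abstract}

\section{Introduction}\label{sec:intro}

A property tester is only required to accept inputs that have the property exactly. Tolerant testing and distance approximation, introduced by Parnas, Ron, and Rubinfeld~\cite{PRR06}, ask for more: the algorithm must tell how far its input is from the property. We study these tasks for monotonicity of Boolean functions.

A function $h\colon\cube\to\R$ is \emph{monotone} if $h(x)\le h(y)$ for all $x\preceq y$, where $\preceq$ is the coordinatewise order. For a Boolean function $f$, let $\epsf$ be the smallest fraction of values of $f$ that must be changed to make it monotone. We call $f$ \emph{$\alpha$-far} from monotone if $\epsf\ge\alpha$. A \emph{$c$-approximation algorithm} receives $\alpha$ and oracle access to such an $f$, and outputs a number in $[\epsf,c\cdot\epsf]$ with probability at least $2/3$. An \emph{$(\eps_1,\eps_2)$-tolerant tester} distinguishes $\epsf\le\eps_1$ from $\epsf\ge\eps_2$ with probability at least $2/3$. An algorithm is \emph{nonadaptive} if its queries do not depend on the answers it receives.

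\begin{definition}[Edges, energy, distances]\label{def:basic}
Let $x^{(i)}$ be the point $x$ with coordinate $i$ flipped. An \emph{$i$-edge} is a pair $(x,y)$ with $x_i=0$ and $y=x^{(i)}$. It is \emph{decreasing} for $h\colon\cube\to\R$ if $h(x)>h(y)$. Writing $s_+=\max\{s,0\}$, the \emph{directed energy} of $h$ is
\[
\cE(h)=\frac1{2^n}\sum_{\text{edges }(x,y)}\big(h(x)-h(y)\big)_+^2 .
\]
Norms, inner products, and the measure $\mu$ of a subset of $\cube$ refer to the uniform distribution. For $q\in\{1,2\}$, let $\dist_q(h)$ be the minimum of $\|h-m\|_q$ over monotone $m\colon\cube\to[0,1]$.
\end{definition}

Pallavoor, Raskhodnikova, and Waingarten~\cite{PRW22} gave a nonadaptive $O(\sqrt{n\log n})$-approximation algorithm with $\poly(n,1/\alpha)$ queries. They also reported an adaptive $O(\sqrt n)$-approximation suggested by Chakrabarty and Seshadhri. At the other end of the range, agnostic learning gives tolerant testers for constants $\eps_1<\eps_2$ with $2^{\widetilde O(\sqrt n)}$ queries. To our knowledge, these were the best upper bounds before this work.

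\subsection{Our Contributions}

\subsubsection{Approximating the Distance to Monotonicity}

Our main result trades queries for accuracy over the whole range of ratios from $\sqrt n$ down to a constant.

\begin{theorem}[Approximation Algorithm]\label{thm:main}
There is a nonadaptive algorithm that, given an integer $1\le k\le\sqrt n$, a parameter $\alpha\in(0,1/2)$, and oracle access to $f\colon\cube\to\{0,1\}$ with $\epsf\ge\alpha$, makes $2^{O(k)}\poly(n,1/\alpha)$ queries and outputs $\hat\eps$ such that, with probability at least $2/3$,
\[
\epsf\le\hat\eps\le 1000\,\frac{\sqrt n}{k}\,\epsf .
\]
In particular, $\poly(n,1/\alpha)$ nonadaptive queries suffice for an $O(\sqrt n/\log n)$-approximation.
\end{theorem}

The algorithm looks for a function $h\colon\cube\to[0,1]$ with a small value of $\|f-h\|_1+\frac{k^2}{n}\cE(h)$. The monotone function closest to $f$ achieves the value $\epsf$, and $k$ steps of accelerated gradient descent started at $f$ reach the value $O(\epsf)$. Each step replaces the value at a point by a Lipschitz function of averages of nearby values. So $h(x)$ is a nested expectation of depth $O(k)$. Multilevel Monte Carlo evaluates it with a constant-factor loss per level, and the queries are nonadaptive. Finally, we show that the value achieved by $h$, plus the size of an explicit fractional matching, is always $\Omega(\epsf\cdot k/\sqrt n)$.

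\subsubsection{Accurate Estimates and Tolerant Testing}

The number of steps of accelerated descent scales as the square root of the smoothness parameter of the objective. For $\cE$, this parameter is $\Theta(n)$. However, a monotone Boolean function moves by at most $\alpha$ in $L^1$ under noise of rate $\alpha/\sqrt n$. We can therefore search only among functions to which this noise has been applied, and doing so lowers the parameter to $O(\sqrt n/\alpha)$.

\begin{theorem}[Accurate Estimation]\label{thm:fine}
Let $\alpha,\delta\in(0,1/2)$ and $L=\min\{n,\sqrt n/\alpha\}$. There is a nonadaptive algorithm that, given oracle access to any $f\colon\cube\to\{0,1\}$, makes
\[
(2n/L)^{O(\sqrt L/\delta)}\cdot\poly(n,1/\alpha)
\]
queries and outputs $\hat\eps$ such that $|\hat\eps-\epsf|\le\delta\epsf+\alpha$ with probability at least $2/3$.
\end{theorem}

The query bound is at most $2^{O(\sqrt n/\delta)}\poly(1/\alpha)$, and it is also at most $(2n)^{O(n^{1/4}/(\delta\sqrt\alpha))}$.

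\begin{corollary}[Tolerant Testing]\label{cor:tolerant}
For all $0\le\eps_1<\eps_2\le1/2$ and $n\ge2$, monotonicity has a nonadaptive $(\eps_1,\eps_2)$-tolerant tester that makes $\exp\big(O\big(\eps_2(\eps_2-\eps_1)^{-3/2}\,n^{1/4}\log n\big)\big)$ queries.
\end{corollary}

Chen, De, Li, Nadimpalli, and Servedio~\cite[Theorem~1]{CDLNS24} proved that for every $\eps\in[1/\sqrt n,1)$ there are $\eps_1,\eps_2$, with $\eps_1=\Theta(\eps)$ and $\eps_2-\eps_1=\Theta(\eps)$, for which nonadaptive tolerant testing of monotonicity or unateness requires $2^{\Omega(n^{1/4}/\sqrt\eps)}$ queries. They asked where the complexity for constant $\eps$ lies between $2^{n^{1/4}}$ and $2^{\sqrt n}$. For their parameters, Corollary~\ref{cor:tolerant} gives $2^{O(n^{1/4}\log n/\sqrt\eps)}$. Their lower bound is thus tight, in both $n$ and $\eps$, up to a factor of $\log n$ in the exponent.

\subsubsection{A Directed Isoperimetric Inequality}

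The analysis needs an inequality for functions that take fractional values on a small set.

\begin{theorem}\label{thm:iso}
Let $h\colon\cube\to[0,1]$.
\begin{enumerate}
\item Let $B\subseteq\cube$ contain all points where $h\notin\{0,1\}$, and let $H$ be the set of decreasing edges of $h$ with no endpoint in $B$. For every $w\colon\cube\to(0,\infty)$,
\[
\dist_1(h)\le40\left(\mu(B)\,\cE(h)+\E[w]\cdot\frac1{2^n}\sum_{(x,y)\in H}\frac1{\max\{w(x),w(y)\}}\right)^{1/2}.
\]
\item $\dist_2(h)^2\le100\,\cE(h)$.
\end{enumerate}
\end{theorem}

Part~1 generalizes the robust inequality of Khot, Minzer, and Safra~\cite{KMS18} in its sharp form from~\cite{PRW22}. Indeed, let $h$ be Boolean, charge each decreasing edge to one of its endpoints, and let $I(x)$ be the number of edges charged to $x$. Taking $B=\emptyset$ and $w=\sqrt I+\tau$ with $\tau\to0$ gives $\dist_1(h)\le40\,\E[\sqrt I]$. Part~2 is not new. It is, up to the constant, the directed Poincar\'e inequality of Fei and Ferreira Pinto~\cite{FF25}. We include a proof because it takes only a few extra lines.

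\subsubsection{Optimality and Unateness}

A function $f$ is \emph{unate} if $x\mapsto f(x\oplus r)$ is monotone for some $r\in\cube$.

\begin{theorem}[Unateness]\label{thm:unate}
Theorems~\ref{thm:main} and~\ref{thm:fine} and Corollary~\ref{cor:tolerant} remain true when $\epsf$ is replaced by the distance from $f$ to the set of unate functions.
\end{theorem}

The next bound is essentially due to~\cite{PRW22}, where it is stated for $k=n^\kappa$ with constant $\kappa$. Section~\ref{sec:lb} verifies that their construction works for all $k$.

\begin{theorem}[Lower Bound, after~\cite{PRW22}]\label{thm:lb}
There is a constant $c>0$ such that, for all large $n$ and all integers $1\le k\le c\sqrt n$, every nonadaptive $(c\sqrt n/k)$-approximation algorithm for the distance to monotonicity, or to unateness, makes more than $2^k$ queries when $\alpha=c/n$.
\end{theorem}

Consequently, the best ratio achievable with $\poly(n,1/\alpha)$ nonadaptive queries is $\Theta(\sqrt n/\log n)$. More generally, let $\alpha=c/n$ and let $\rho$ lie between a large constant and $\sqrt n/\log n$. Then the nonadaptive query complexity of $\rho$-approximation is $2^{\Theta(\sqrt n/\rho)}$. We do not determine whether the factor $\log n$ in Corollary~\ref{cor:tolerant} is necessary, or whether adaptive algorithms can do better.

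\subsection{Comparison to Other Approaches}

The algorithm of~\cite{PRW22} estimates the sizes of matchings of decreasing edges. For the antimajority function, every such matching has $O(2^n/\sqrt n)$ edges although the distance is constant. A ratio of $o(\sqrt n)$ therefore requires a different certificate. One could match violating pairs at distance up to $k$, but the resulting graph can have degree $n^{\Omega(k)}$ for small $k$, and the standard sublinear matching algorithms explore it adaptively. Our algorithm never searches for such pairs.

Learning a nearby monotone function cannot give Corollary~\ref{cor:tolerant}, since learning monotone functions takes $2^{\Omega(\sqrt n)}$ queries~\cite{BCOST15}. We only evaluate $h$ at a few points.

Finally, Chakrabarty et al.~\cite{CCRSW25} derived a directed Talagrand inequality for real-valued functions from the Boolean one. Their inequality loses a factor of $\sqrt{\log n}$, and a tight tradeoff leaves no room for such a loss. This is why we prove Theorem~\ref{thm:iso} directly.

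\subsection{Previous Work}

Monotonicity testing goes back to~\cite{GGLRS00,DGLRRS99}. For constant distance parameter, the standard problem can be solved with $\widetilde O(\sqrt n)$ queries~\cite{KMS18} and requires $n^{1/2-o(1)}$ queries even adaptively~\cite{CCCPS25}. Fattal and Ron~\cite{FR10} gave $O(n)$-approximations of the distance, and an $n/k$-approximation in time exponential in $k$. Black, Kalemaj, and Raskhodnikova~\cite{BKR24} extended the ratio $O(\sqrt{n\log n})$ to real-valued functions. The $2^{\widetilde O(\sqrt n)}$ query bound follows from~\cite{BT96,KKMS08}, and matching running times were obtained in~\cite{LRV22,LV23}. For juntas, Nadimpalli and Patel~\cite{NP24} obtained a similar square-root saving in the exponent, using linear local estimators.

Several of our tools are borrowed. The accelerated method is that of Nesterov~\cite{Nes83}, in the form of Beck and Teboulle~\cite{BT09}. Multilevel Monte Carlo~\cite{Gil08} was applied to repeatedly nested expectations in~\cite{BJK20,SW23}. The directed energy and its gradient flow were studied in~\cite{Fer24,FF25}. The proof of Theorem~\ref{thm:iso} follows the switching and telescoping scheme of~\cite{KMS18,PRW22}, phrased with the tracker functions of Black, Chakrabarty, and Seshadhri~\cite{BCS23}. We prove the versions of these tools that we need.

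\section{Approximation Algorithms for the Distance to Monotonicity}\label{sec:alg}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:fine}, assuming Theorem~\ref{thm:iso}. Fix $f\colon\cube\to\{0,1\}$. Random variables are written in boldface, and $\clip(s)$ is the point of $[0,1]$ closest to $s$.

\begin{definition}\label{def:score}
For $h\colon\cube\to[0,1]$ and $\lambda>0$, let
\[
\Phi_\lambda(h)=\|f-h\|_1+\lambda\,\cE(h).
\]
Let $B(h)=\{x:|f(x)-h(x)|>1/4\}$, and let $H(h)$ be the set of decreasing edges of $f$ with no endpoint in $B(h)$. With $\deg(x)$ denoting the number of edges of $H(h)$ incident on $x$, let
\[
W(h)=\frac1{2^n}\sum_{(x,y)\in H(h)}\frac1{\max\{\deg(x),\deg(y)\}} .
\]
\end{definition}

The first lemma shows that every $h$ certifies an upper bound on $\epsf$. The second provides local access to an $h$ for which this bound is good.

\begin{lemma}\label{lem:cert}
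For all $h\colon\cube\to[0,1]$, $R\ge1$, and $\delta\in(0,1)$:
\begin{enumerate}
\item $W(h)\le\epsf$;
\item $\epsf\le84R\,\big(\Phi_{1/R^2}(h)+W(h)\big)$;
\item $(1-\delta)\,\epsf\le\Phi_{50/\delta}(h)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $L\in[1,n]$, $\lambda\ge1/L$, and $\xi\in(0,1)$, and let $T\ge1$ be an integer. Set $p=0$ if $L=n$, and $p=1/(10L)$ otherwise. There is a randomized procedure $\Smooth_{L,\lambda,T,\xi}$ that takes $x\in\cube$, outputs a number in $[0,1]$, and has the following properties.
\begin{enumerate}
\item It makes $(2n/L)^{O(T)}(\lambda n/\xi)^5$ queries to $f$. They have the form $x\oplus\bs\nu$, where the shifts $\bs\nu$ are determined by the random seed alone and do not depend on $x$ or $f$.
\item For every $x$, let $\bs h(x)$ be the output of an independent run on $x$. With probability at least $9/10$,
\[
\Phi_\lambda(\bs h)\le\Big(1+\frac{8\lambda L}{T^2}\Big)\epsf+p\sqrt n+\xi .
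\]
\end{enumerate}
\end{lemma}

We prove the lemmas in Sections~\ref{sec:cert} and~\ref{sec:key}. To estimate $\Phi_\lambda$ and $W$, we write them as averages of local terms. Let
\[
\phi_h(x)=|f(x)-h(x)|+\lambda\sum_{i:\,x_i=0}\big(h(x)-h(x^{(i)})\big)_+^2,
\qquad
w_h(x)=\sum_{y:\,(x,y)\in H(h)}\frac1{\max\{\deg(x),\deg(y)\}} .
\]
Then $\Phi_\lambda(h)=\E[\phi_h]$ and $W(h)=\E[w_h]$. Moreover, $0\le\phi_h\le1+\lambda n$ and $0\le w_h\le1$. Both terms are determined by the values of $f$ and $h$ within Hamming distance $2$ of $x$.

\begin{algorithm}[ht]
\caption{$\ApproxDist(k,\alpha,f)$}\label{alg:main}
\SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
\Input{An integer $1\le k\le\sqrt n$; $\alpha\in(0,1/2)$; oracle access to $f$.}
\Output{An estimate of $\epsf$.}
\DontPrintSemicolon
\BlankLine
\nl Set $R\gets\sqrt n/k$, $\lambda\gets1/R^2$, $\xi\gets\alpha/3$, and $t\gets\lceil2(2+\lambda n)^2/\xi^2\rceil$.\;
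\nl Sample $\bs x_1,\dots,\bs x_t$ uniformly and independently from $\cube$.\;
\nl For each distinct point $y$ within distance $2$ of some $\bs x_j$, query $f(y)$ and set $\bs h(y)\gets\Smooth_{n,\lambda,k,\xi}(y)$.\;
\nl Set $\hat{\bs Z}\gets\frac1t\sum_{j}\big(\phi_{\bs h}(\bs x_j)+w_{\bs h}(\bs x_j)\big)$.\;
\nl \Return{$\min\{1/2,\ 84R(\hat{\bs Z}+\xi)\}$}.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Algorithm~\ref{alg:main} is nonadaptive, and it makes $O(tn^2)\cdot2^{O(k)}(k^2/\xi)^5=2^{O(k)}n^2/\alpha^7$ queries. For the analysis, we may assume that $\bs h$ is drawn on all of $\cube$ before the samples are chosen. Let $\bs Z=\Phi_\lambda(\bs h)+W(\bs h)$.

Here $L=n$, $p=0$, and $\lambda L=T^2=k^2$. By Lemma~\ref{lem:key} and part~1 of Lemma~\ref{lem:cert}, $\bs Z\le10\epsf+\xi$ with probability at least $9/10$. For every fixed $\bs h$, Hoeffding's inequality gives $|\hat{\bs Z}-\bs Z|\le\xi$ with probability at least $1-2e^{-4}$. Both events hold with probability more than $2/3$. When they do, part~2 of Lemma~\ref{lem:cert} yields
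\[
\epsf\le84R\bs Z\le84R(\hat{\bs Z}+\xi)\le84R(10\epsf+3\xi)\le924R\,\epsf .
\]
Since $\epsf\le1/2$, taking the minimum with $1/2$ preserves both bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
Set $\lambda=50/\delta$, $T=\lceil20\sqrt L/\delta\rceil$, and $\xi=\alpha/3$. Run Steps~2 and~3 of Algorithm~\ref{alg:main} with $t=\lceil2(2+\lambda n)^2/\xi^2\rceil$ and the procedure $\Smooth_{L,\lambda,T,\xi}$. Output the average of the values $\phi_{\bs h}(\bs x_j)$. The query bound follows from Lemma~\ref{lem:key}, because the factor $\poly(1/\delta)$ is absorbed by the exponential term.

We have $8\lambda L/T^2\le\delta$ and $p\sqrt n\le\alpha/10$. By Lemma~\ref{lem:key} and part~3 of Lemma~\ref{lem:cert}, with probability at least $9/10$,
\[
(1-\delta)\epsf\le\Phi_\lambda(\bs h)\le(1+\delta)\epsf+\alpha/10+\alpha/3 .
\]
The sampling error is at most $\alpha/3$ with probability at least $1-2e^{-4}$.
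\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tolerant}]
Let $\gamma=\eps_2-\eps_1$. Apply Theorem~\ref{thm:fine} with $\alpha=\gamma/5$ and $\delta=\gamma/(5\eps_2)$. When it succeeds, the estimate is at most $\eps_1+2\gamma/5$ if $\epsf\le\eps_1$, and at least $\eps_2-2\gamma/5$ if $\epsf\ge\eps_2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cert}}\label{sec:cert}

Write $B=B(h)$, $H=H(h)$, $W=W(h)$, and $\eta=\|f-h\|_1$.

\emph{Part 1.} Let $C$ be the set on which $f$ differs from a closest monotone Boolean function. Every edge of $H$ has an endpoint in $C$. The edges of $H$ incident on any one point contribute at most $1$ to $2^nW$. Hence $W\le\mu(C)=\epsf$.

\emph{Part 2.} Let $\bar h=\clip(2h-1/2)$. This function equals $f$ outside $B$, so its decreasing edges with no endpoint in $B$ are exactly the edges of $H$. The map $s\mapsto\clip(2s-1/2)$ is nondecreasing and $2$-Lipschitz, so $\cE(\bar h)\le4\cE(h)$. By Markov's inequality, $\mu(B)\le4\eta$.

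Apply part~1 of Theorem~\ref{thm:iso} to $\bar h$ with $w=\deg+\tau$, and let $\tau\to0$. Since $\E[\deg]=2|H|/2^n\le2\cE(\bar h)$, we get
\[
\dist_1(\bar h)\le40\sqrt{(\mu(B)+2W)\,\cE(\bar h)}\le160\sqrt{(\eta+W)\,\cE(h)}\le80R\Big(\eta+W+\frac{\cE(h)}{R^2}\Big).
\]
If $m\colon\cube\to[0,1]$ is monotone and $\bs\theta$ is uniform in $[0,1]$, then $\one[m>\bs\theta]$ is monotone and has expected distance $\|f-m\|_1$ from $f$. Therefore $\epsf\le\|f-\bar h\|_1+\dist_1(\bar h)\le4\eta+\dist_1(\bar h)$, and part~2 follows.

\emph{Part 3.} By part~2 of Theorem~\ref{thm:iso}, there is a monotone $m\colon\cube\to[0,1]$ with $\|h-m\|_2^2\le100\,\cE(h)$. Let $\bs\theta$ be uniform in $[\delta/2,1-\delta/2]$. For every $x$, using $s-\delta/2\le s^2/(2\delta)$,
\begin{align*}
(1-\delta)\Pr\big[\one[m(x)>\bs\theta]\ne f(x)\big]
&\le\big(|f(x)-m(x)|-\delta/2\big)_+\\
&\le|f(x)-h(x)|+\frac{(h(x)-m(x))^2}{2\delta}.
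\end{align*}
Averaging over $x$ gives $(1-\delta)\epsf\le\eta+50\,\cE(h)/\delta$. \qed

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}

The proof has two stages. We first define, by $T$ steps of descent, a deterministic function $h^*$ for which $\Phi_\lambda(h^*)$ is small. We then show how to estimate $h^*(x)$ with few queries.

\paragraph{The objective.}
Let $\bs\nu\in\cube$ have independent bits, each equal to $1$ with probability $p$. The noise operator is $Nu(x)=\E[u(x\oplus\bs\nu)]$. It is self-adjoint and multiplies the Fourier coefficient $\hat u(S)$ by $(1-2p)^{|S|}$. It preserves monotonicity and the range $[0,1]$. A monotone Boolean function $g$ has total influence at most $\sqrt n$ (see~\cite[Chapter~2]{OD14}). Applying the noise one coordinate at a time, we obtain
\begin{equation}\label{eq:noise}
\|Ng-g\|_1=\Pr[g(\bs x)\ne g(\bs x\oplus\bs\nu)]\le p\sqrt n .
\end{equation}
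For all $g\colon\cube\to\R$, define the convex differentiable function
\[
\Gamma(g)=\E[f]+\langle1-2f,Ng\rangle+\lambda\,\cE(Ng).
\]
Let $\mathcal K$ be the set of $[0,1]$-valued functions. For $g\in\mathcal K$ we have $\Gamma(g)=\Phi_\lambda(Ng)$. With $\psi_0(s)=\max\{s,0\}$ and $\psi_1(s)=\min\{s,0\}$, the gradients are
\begin{equation}\label{eq:grad}
\nabla\Gamma(g)=N\big(1-2f+\lambda(\nabla\cE)(Ng)\big),
\qquad
(\nabla\cE)(v)(x)=2\sum_{i=1}^n\psi_{x_i}\big(v(x)-v(x^{(i)})\big).
\end{equation}

\begin{claim}\label{clm:smooth}
Let $\beta=4\lambda L$. For all $g,u\colon\cube\to\R$, we have $\Gamma(g+u)\le\Gamma(g)+\langle\nabla\Gamma(g),u\rangle+\frac\beta2\|u\|_2^2$.
\end{claim}

\begin{proof}
Since $(s+t)_+^2\le s_+^2+2s_+t+t^2$, the difference $\Gamma(g+u)-\Gamma(g)-\langle\nabla\Gamma(g),u\rangle$ is at most
\[
\frac{\lambda}{2^n}\sum_{\text{edges }(x,y)}\big(Nu(x)-Nu(y)\big)^2=2\lambda\sum_{S\subseteq[n]}|S|(1-2p)^{2|S|}\,\hat u(S)^2 .
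\]
It remains to check that $j(1-2p)^{2j}\le L$ for $0\le j\le n$. This is clear if $L=n$. Otherwise, $j(1-2p)^{2j}\le je^{-4pj}\le1/(4ep)\le L$.
\end{proof}

\paragraph{The descent.}
Let $s_0=0$, and let $s_{t+1}\ge1$ solve $s_{t+1}^2-s_{t+1}=s_t^2$. Then $s_{t+1}\ge s_t+1/2$, so $s_T\ge T/2$. Put $\gamma_t=(s_t-1)/s_{t+1}\in[-1,1]$. Starting from $g_{-1}=g_0=f$, define
\begin{equation}\label{eq:fista}
y_t=g_t+\gamma_t(g_t-g_{t-1}),\qquad g_{t+1}=\clip\Big(y_t-\frac1\beta\nabla\Gamma(y_t)\Big),
\end{equation}
where $\clip$ acts pointwise. Let $h^*=Ng_T$.

The next claim is the guarantee of~\cite{BT09}. We repeat the argument because we compare with a function $u$ that need not minimize $\Gamma$.

\begin{claim}\label{clm:fista}
For every $u\in\mathcal K$, we have $\Gamma(g_T)\le\Gamma(u)+2\beta\|u-f\|_2^2/T^2$.
\end{claim}

\begin{proof}
The function $g_{t+1}$ minimizes over $\mathcal K$ the $\beta$-strongly convex quadratic
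\[
Q(v)=\Gamma(y_t)+\langle\nabla\Gamma(y_t),v-y_t\rangle+\tfrac\beta2\|v-y_t\|_2^2 .
\]
By Claim~\ref{clm:smooth}, strong convexity of $Q$, and convexity of $\Gamma$, every $v\in\mathcal K$ satisfies
\[
\Gamma(g_{t+1})\le Q(g_{t+1})\le Q(v)-\tfrac\beta2\|v-g_{t+1}\|_2^2\le\Gamma(v)+\tfrac\beta2\big(\|v-y_t\|_2^2-\|v-g_{t+1}\|_2^2\big).
\]
Take $v=(1-1/s_{t+1})g_t+u/s_{t+1}$, and put $z_t=g_t+(s_t-1)(g_t-g_{t-1})$. Then $v-y_t=(u-z_t)/s_{t+1}$ and $v-g_{t+1}=(u-z_{t+1})/s_{t+1}$. Let $e_t=\Gamma(g_t)-\Gamma(u)$. By convexity, $\Gamma(v)-\Gamma(u)\le(1-1/s_{t+1})e_t$. Multiplying by $s_{t+1}^2$ gives
\[
s_{t+1}^2e_{t+1}\le s_t^2e_t+\tfrac\beta2\big(\|u-z_t\|_2^2-\|u-z_{t+1}\|_2^2\big).
\]
Summing over $0\le t<T$ and using $s_0=0$ and $z_0=f$, we get $s_T^2e_T\le\frac\beta2\|u-f\|_2^2$.
\end{proof}

Let $u$ be a monotone Boolean function closest to $f$. Then $\|u-f\|_2^2=\epsf$ and $\cE(Nu)=0$. By~\eqref{eq:noise}, $\Gamma(u)\le\epsf+p\sqrt n$. Claim~\ref{clm:fista} now gives
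\begin{equation}\label{eq:hstar}
\Phi_\lambda(h^*)=\Gamma(g_T)\le\Big(1+\frac{8\lambda L}{T^2}\Big)\epsf+p\sqrt n .
\end{equation}

\paragraph{Local evaluation.}
Estimating every expectation in~\eqref{eq:fista} separately to high accuracy would multiply the cost by a large factor at every level. The multilevel estimator below avoids this by making most of its recursive calls at low accuracy.

\begin{definition}[Nested program]\label{def:program}
A \emph{nested program} of depth $D\ge1$ with constant $\Lambda\ge1$ defines functions $u_0=f,u_1,\dots,u_D$ on $\cube$. For each $d\ge1$, it specifies indices $d_1,d_2,d_3<d$, a random variable $\bs\omega$ with finite support, shifts $\nu_1(\omega),\nu_2(\omega),\nu_3(\omega)\in\cube$, and maps $\varphi_{x,\omega}\colon\R^3\to\R$. None of these depends on $f$. It sets
\[
u_d(x)=\E_{\bs\omega}\Big[\varphi_{x,\bs\omega}\big(u_{d_1}(x\oplus\nu_1(\bs\omega)),\,u_{d_2}(x\oplus\nu_2(\bs\omega)),\,u_{d_3}(x\oplus\nu_3(\bs\omega))\big)\Big].
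\]
We require $|\varphi_{x,\omega}(0)|\le\Lambda$ and $|\varphi_{x,\omega}(s)-\varphi_{x,\omega}(s')|\le\Lambda\sum_{r=1}^3|s_r-s'_r|$ for all $s,s'\in\R^3$.
\end{definition}

\begin{claim}\label{clm:mlmc}
For every nested program and $\zeta\in(0,1)$, the value $u_D(x)$ can be estimated with mean squared error at most $\zeta^2$ using $(2\Lambda)^{O(D)}\zeta^{-5}$ queries. The queries are shifts of $x$ that depend only on the random seed.
\end{claim}

\begin{proof}
We define estimators $\bs U_{d,\ell}(x)$ for all integers $\ell\ge0$ by recursion on $d$. Let $\bs U_{0,\ell}(x)=f(x)$. For $d\ge1$, let $\bs V_j(\omega)$ be the result of applying $\varphi_{x,\omega}$ to fresh runs of $\bs U_{d_r,j}(x\oplus\nu_r(\omega))$ for $r=1,2,3$. Let
\[
\bs Y_0=\bs V_0(\bs\omega),\qquad \bs Y_j=\bs V_j(\bs\omega)-\bs V_{j-1}(\bs\omega)\quad(j\ge1),
\]
with the same $\bs\omega$ in both terms of the difference. Then $\bs U_{d,\ell}(x)$ is the sum, over $j=0,\dots,\ell$, of the average of $16^{\ell-j}$ copies of $\bs Y_j$. All copies are independent. The query locations have the required form.

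The estimator $\bs U_{d,\ell}$ makes at most $12^d32^\ell$ queries. This holds for $d=0$, and the inductive step is $\sum_{j\le\ell}16^{\ell-j}\cdot6\cdot12^{d-1}32^j\le12^d32^\ell$.

Let $K=11\Lambda$, and write $\|\bs X\|=\sqrt{\E[\bs X^2]}$. We prove by induction on $d$ that
\[
\|\bs U_{d,\ell}(x)-u_d(x)\|\le K^d2^{-\ell}\qquad\text{for all $x$ and $\ell$.}
\]
The case $d=0$ is trivial. For $d\ge1$, let $V(\omega)$ be $\varphi_{x,\omega}$ applied to the exact values, and let $\kappa=3\Lambda K^{d-1}$. The inductive hypothesis and the Lipschitz condition give $\|\bs V_j(\bs\omega)-V(\bs\omega)\|\le\kappa2^{-j}$.

By telescoping, $\E[\bs U_{d,\ell}(x)]=\E[\bs V_\ell(\bs\omega)]$, so the bias is at most $\kappa2^{-\ell}$. For $j\ge1$, the triangle inequality gives $\|\bs Y_j\|\le3\kappa2^{-j}$. The same bound holds for $j=0$. Indeed, $|\varphi_{x,\omega}(s)|\le\Lambda+3\Lambda\max_r|s_r|$, so induction on $d$ shows that always $|\bs Y_0|=|\bs U_{d,0}(x)|\le(4\Lambda)^d\le3\kappa$. Hence the mean squared error is at most
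\[
\kappa^24^{-\ell}+\sum_{j=0}^\ell\frac{9\kappa^24^{-j}}{16^{\ell-j}}\le13\kappa^24^{-\ell}\le K^{2d}4^{-\ell}.
\]
Taking $\ell=\lceil\log_2(K^D/\zeta)\rceil$ gives error at most $\zeta^2$ with at most $12^D(2K^D/\zeta)^5$ queries.
\end{proof}

By~\eqref{eq:grad} and $\lambda/\beta=1/(4L)$, one iteration of~\eqref{eq:fista} consists of five steps, where $\bs i$ is uniform in $[n]$:
\begin{align*}
y_t(x)&=(1+\gamma_t)g_t(x)-\gamma_tg_{t-1}(x),\\
v_t(x)&=\E_{\bs\nu}[y_t(x\oplus\bs\nu)],\\
a_t(x)&=\E_{\bs i}\Big[\frac{1-2f(x)}\beta+\frac n{2L}\,\psi_{x_{\bs i}}\big(v_t(x)-v_t(x^{(\bs i)})\big)\Big],\\
b_t(x)&=\E_{\bs\nu}[a_t(x\oplus\bs\nu)],\\
g_{t+1}(x)&=\clip\big(y_t(x)-b_t(x)\big).
\end{align*}
Since $\beta\ge4$ and $|\gamma_t|\le1$, each step fits Definition~\ref{def:program} with $\Lambda=2n/L$. Thus $h^*=Ng_T$ is computed by a nested program of depth $5T+1$.

The procedure $\Smooth$ runs the estimator of Claim~\ref{clm:mlmc} for $h^*(x)$ with $\zeta=\xi/(30\lambda n)$ and clips the result to $[0,1]$. This proves part~1 of the lemma.

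Clipping does not increase the error, so $\E\|\bs h-h^*\|_1\le\zeta$. By Markov's inequality, $\|\bs h-h^*\|_1\le10\zeta$ with probability at least $9/10$. The map $s\mapsto s_+^2$ is $2$-Lipschitz on $[-1,1]$, each point lies on $n$ edges, and $\lambda n\ge1$. On this event, therefore,
\[
|\Phi_\lambda(\bs h)-\Phi_\lambda(h^*)|\le(1+2\lambda n)\|\bs h-h^*\|_1\le30\lambda n\zeta=\xi .
\]
Together with~\eqref{eq:hstar}, this proves part~2. \qed

\section{Proof of the Isoperimetric Inequalities}\label{sec:iso}

We now prove Theorem~\ref{thm:iso}. Following~\cite{KMS18,BCS23}, we sort $h$ along a random set of dimensions and view the resulting value at a point as a function of that set. An undirected inequality bounds the fluctuation of this function. The additional idea is to encode $B$ and $w$ in a second function that is sorted alongside $h$.

\begin{definition}[Switch operator~\cite{DGLRRS99,GGLRS00}]
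For $u\colon\cube\to\R$ and $i\in[n]$, the function $\sw_iu$ is obtained from $u$ by exchanging the two values on every decreasing $i$-edge. For a list $\sigma$ of dimensions, $\sw_\sigma$ applies the corresponding operators in order.
\end{definition}

A function $c\colon\R^2\to[0,\infty)$ is \emph{submodular} if $c(s,t)+c(s',t')\le c(s,t')+c(s',t)$ whenever $s\le s'$ and $t\le t'$. Examples are convex functions of $s-t$, and products of a nondecreasing function of $s$ with a nonincreasing function of $t$. We call $c$ a \emph{directed cost} if it is submodular and vanishes when $s\le t$. In that case, $\bar c(s,t)=c(s,t)+c(t,s)$ is submodular too. We use two directed costs:
\[
c_1(s,t)=(s-t)_+^2,\qquad c_2(s,t)=\min\{s_+,(-t)_+\}=\int_0^\infty\one[s>r]\,\one[t<-r]\,dr .
\]
Let $\cE_i^c(u)=2^{-n}\sum_{i\text{-edges }(x,y)}c(u(x),u(y))$, and let $\cE_J^c=\sum_{i\in J}\cE_i^c$ for $J\subseteq[n]$. Thus $\cE=\cE^{c_1}_{[n]}$.

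\begin{fact}\label{fact:switch}
Let $u,v\colon\cube\to\R$, and let $c$ be submodular.
\begin{enumerate}
\item The operator $\sw_i$ preserves the multiset of values. If $u\le v$, then $\sw_iu\le\sw_iv$. If $\chi\colon\R\to\R$ is nondecreasing, then $\sw_i(\chi\circ u)=\chi\circ\sw_iu$.
\item $\E[c(\sw_iu,\sw_iv)]\le\E[c(u,v)]$. In particular, $\|\sw_iu-\sw_iv\|_q\le\|u-v\|_q$ for $q\in\{1,2\}$.
\item $\cE_i^c(\sw_ju)\le\cE_i^c(u)$ for $j\ne i$. In particular, $\sw_\sigma u$ has no decreasing edges along the dimensions in $\sigma$.
\end{enumerate}
\end{fact}

\begin{proof}
On each $i$-edge, $\sw_i$ puts the minimum at the lower endpoint and the maximum at the upper one. This gives part~1, and part~2 is submodularity applied to each $i$-edge. For part~3, apply part~2 to the restrictions of $u$ to $x_i=0$ and $x_i=1$. The last statement is the case $c=c_1$.
\end{proof}

Given $J\subseteq[n]$, an ordering $\sigma$ of $J$, and $S\subseteq J$, let $u_S$ be the result of switching $u$ along the dimensions of $S$ in the order $\sigma$. The dependence on $\sigma$ is left implicit. We write $\bs S$ for a uniformly random subset of $J$, and set
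\[
\Delta_q(\sigma)=\E_{\bs S}\big\|h_{\bs S}-\bar h_\sigma\big\|_q,\qquad\text{where }\bar h_\sigma=\E_{\bs S}[h_{\bs S}].
\]

\begin{claim}\label{clm:tracker}
For every directed cost $c$, every $i\in J$, and every $S\subseteq J\setminus\{i\}$,
\[
\E_{\bs x}\big[\bar c\big(u_S(\bs x),u_{S\cup\{i\}}(\bs x)\big)\big]\le2\,\cE_i^c(u).
\]
\end{claim}

\begin{proof}
Let $v$ be the result of switching $u$ along the elements of $S$ that precede $i$. Each decreasing $i$-edge of $v$ contributes its cost to $\bar c(v,\sw_iv)$ at both endpoints, and the other $i$-edges contribute nothing. So $\E[\bar c(v,\sw_iv)]=2\cE_i^c(v)\le2\cE_i^c(u)$ by part~3 of Fact~\ref{fact:switch}. The functions $u_S$ and $u_{S\cup\{i\}}$ are obtained by applying the same switches to $v$ and $\sw_iv$. Part~2 of Fact~\ref{fact:switch} finishes the proof.
\end{proof}

The next lemma is the telescoping argument of~\cite{KMS18}, with the geometric sum introduced in~\cite{PRW22}.

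\begin{lemma}\label{lem:telescope}
Let $q\in\{1,2\}$ and $b_1,\dots,b_n\ge0$. Suppose that $\Delta_q(\sigma)^2\le\sum_{i\in J}b_i$ for every $J\subseteq[n]$ and every ordering $\sigma$ of $J$. Then $\dist_q(h)\le14\big(\sum_{i=1}^nb_i\big)^{1/2}$.
\end{lemma}

\begin{proof}
Let $\Psi(J)=\E\|h-\sw_{\bs\sigma}h\|_q$, where $\bs\sigma$ is a uniformly random ordering of $J$. Then $\Psi(\emptyset)=0$, and $\dist_q(h)\le\Psi([n])$ by Fact~\ref{fact:switch}.

Fix $J$, $\sigma$, and $S\subseteq J$. Let $\mathbb T$ switch along $J\setminus S$ in the order $\sigma$. The operator $\mathbb T$ is nonexpansive and fixes $h_{J\setminus S}$. Hence $\|\mathbb Th_S-h_S\|_q\le2\|h_S-h_{J\setminus S}\|_q$, and
\[
\|h-\mathbb Th_S\|_q\le\|h-h_S\|_q+2\|h_S-\bar h_\sigma\|_q+2\|h_{J\setminus S}-\bar h_\sigma\|_q .
\]
Now average over uniformly random $\bs\sigma$ and $\bs S$. Listing $\bs S$ and then $J\setminus\bs S$, each in the order $\bs\sigma$, produces a uniformly random ordering of $J$, by symmetry. Therefore
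\[
\Psi(J)\le\E_{\bs S}[\Psi(\bs S)]+4\Big(\sum_{i\in J}b_i\Big)^{1/2}.
\]
Let $\bs J_0=[n]$, and let $\bs J_{j+1}$ be a uniformly random subset of $\bs J_j$. Each dimension lies in $\bs J_j$ with probability $2^{-j}$, so $\E[\Psi(\bs J_j)]\to0$. Iterating the last inequality and applying Jensen's inequality gives
\[
\Psi([n])\le4\sum_{j\ge0}2^{-j/2}\Big(\sum_{i=1}^nb_i\Big)^{1/2}\le14\Big(\sum_{i=1}^nb_i\Big)^{1/2}.\qedhere
\]
\end{proof}

We also need an undirected inequality. It comes from the standard semigroup proof of the $L^1$ Poincar\'e inequality on the cube (compare~\cite{BL08,IHV20}). What matters for us is that the bound on $\sum_iF_i^2$ holds at every point.

\begin{fact}\label{fact:flow}
For every $G\colon\{-1,1\}^J\to\R$, there are functions $F_i\colon\{-1,1\}^J\to\R$, for $i\in J$, such that $F_i$ does not depend on coordinate $i$, $\sum_iF_i(z)^2\le\pi^2/4$ for all $z$, and
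\[
\E\big|G-\E[G]\big|\le\frac12\sum_{i\in J}\E_{\bs z}\Big[\big|G(\bs z)-G(\bs z^{(i)})\big|\cdot|F_i(\bs z)|\Big].
\]
\end{fact}

\begin{proof}
Let $\chi=\mathrm{sign}(G-\E[G])\in\{-1,1\}$, extended multilinearly to $[-1,1]^J$. Define $F_i(z)=\int_0^1(\partial_i\chi)(\rho z)\,d\rho$. This function does not depend on $z_i$, and $\chi(z)-\E[\chi]=\sum_iz_iF_i(z)$. Thus
\[
\E\big|G-\E[G]\big|=\E\big[G\cdot(\chi-\E[\chi])\big]=\frac12\sum_i\E\big[(G(\bs z)-G(\bs z^{(i)}))\,\bs z_iF_i(\bs z)\big].
\]
Fix $z$ and $\rho<1$. Let $\bs y\in\{-1,1\}^J$ have independent coordinates with means $\rho z_i$. The variables $(\bs y_i-\rho z_i)/\sqrt{1-\rho^2}$ are orthonormal, and their inner products with $\chi(\bs y)$ are $\sqrt{1-\rho^2}\,(\partial_i\chi)(\rho z)$. By Bessel's inequality, $\sum_i(\partial_i\chi)(\rho z)^2\le1/(1-\rho^2)$. By Minkowski's inequality, $(\sum_iF_i(z)^2)^{1/2}\le\int_0^1(1-\rho^2)^{-1/2}d\rho=\pi/2$.
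\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Fix $J$ and an ordering $\sigma$ of $J$. Draw $\bs x\in\cube$ and $\bs S\subseteq J$ uniformly and independently, and let $\bs G=h_{\bs S}(\bs x)$. A superscript $i$ on a random variable means that $\bs S$ is replaced by $\bs S\triangle\{i\}$. Since $\bar c_1(s,t)=(s-t)^2$, Claim~\ref{clm:tracker} gives
\begin{equation}\label{eq:G}
\sum_{i\in J}\E\big[(\bs G-\bs G^i)^2\big]\le2\,\cE_J^{c_1}(h).
\end{equation}

\emph{Part 2.} Apply the usual Poincar\'e inequality to $S\mapsto h_S(x)$ for each $x$. It gives $\Delta_2(\sigma)^2\le\frac14\sum_i\E[(\bs G-\bs G^i)^2]\le\frac12\cE_J^{c_1}(h)$. By Lemma~\ref{lem:telescope}, $\dist_2(h)^2\le98\,\cE(h)$.

\emph{Part 1.} Define $a(x)=0$ for $x\in B$, and $a(x)=(2h(x)-1)/w(x)$ otherwise. Then
\begin{equation}\label{eq:a}
\one[a>0]\le h\le\one[a\ge0]
\qquad\text{and}\qquad
\cE^{c_2}_{[n]}(a)=\frac1{2^n}\sum_{(x,y)\in H}\frac1{\max\{w(x),w(y)\}} .
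\end{equation}
Let $\bs A=a_{\bs S}(\bs x)$. Let $\bs Q=1/|\bs A|$ if $\bs A\ne0$, and $\bs Q=0$ otherwise. By part~1 of Fact~\ref{fact:switch}, $a_S$ has the same multiset of values as $a$, and the inequalities in~\eqref{eq:a} hold for $a_S$ and $h_S$. Therefore
\[
\Pr[\bs A=0]=\mu(B),\qquad\E[\bs Q]\le\E[w],\qquad\bs G=\one[\bs A>0]\ \text{ whenever }\bs A\ne0 .
\]
Suppose that $\bs A$ and $\bs A^i$ are nonzero and $\bs G\ne\bs G^i$. Then $|\bs G-\bs G^i|=1$, and $\bs A$ and $\bs A^i$ have opposite signs, so $\bar c_2(\bs A,\bs A^i)=1/\max\{\bs Q,\bs Q^i\}$. It follows that, in all cases,
\begin{equation}\label{eq:split}
|\bs G-\bs G^i|\le\big(\one[\bs A=0]+\one[\bs A^i=0]\big)\,|\bs G-\bs G^i|+\sqrt{\bar c_2(\bs A,\bs A^i)\,(\bs Q+\bs Q^i)} .
\end{equation}

For each $x$, apply Fact~\ref{fact:flow} to $S\mapsto h_S(x)$, identifying subsets of $J$ with points of $\{-1,1\}^J$. We obtain random variables $\bs F_i$ with $\bs F_i^i=\bs F_i$ and $\sum_i\bs F_i^2\le\pi^2/4$, such that
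\[
\Delta_1(\sigma)\le\frac12\sum_{i\in J}\E\big[|\bs G-\bs G^i|\,|\bs F_i|\big].
\]
We bound the sum using~\eqref{eq:split}, the symmetry between $\bs S$ and $\bs S\triangle\{i\}$, and the Cauchy--Schwarz inequality. By~\eqref{eq:G}, the first term of~\eqref{eq:split} contributes at most
\[
2\Big(\sum_i\E\big[\one[\bs A=0]\,\bs F_i^2\big]\Big)^{1/2}\Big(\sum_i\E\big[(\bs G-\bs G^i)^2\big]\Big)^{1/2}\le\pi\sqrt{2\mu(B)\,\cE_J^{c_1}(h)} .
\]
By Claim~\ref{clm:tracker} for $a$ and $c_2$, the second term contributes at most
\[
\Big(\sum_i\E\big[\bar c_2(\bs A,\bs A^i)\big]\Big)^{1/2}\Big(2\sum_i\E\big[\bs Q\,\bs F_i^2\big]\Big)^{1/2}\le\pi\sqrt{\E[w]\,\cE_J^{c_2}(a)} .
\]
Since $(\sqrt{2s}+\sqrt t)^2\le3(s+t)$, we conclude that
\[
\Delta_1(\sigma)^2\le\frac{3\pi^2}4\sum_{i\in J}\Big(\mu(B)\,\cE_i^{c_1}(h)+\E[w]\,\cE_i^{c_2}(a)\Big).
\]
Part~1 follows from Lemma~\ref{lem:telescope} and~\eqref{eq:a}, because $7\sqrt3\,\pi<40$.
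\end{proof}

\section{A Matching Nonadaptive Lower Bound}\label{sec:lb}

We prove Theorem~\ref{thm:lb} with the distributions of~\cite{PRW22}. The only change is that we fill their erased layers with alternating values, which enforces the promise that the distance is at least $\alpha$.

Irrelevant variables do not affect either distance, so we may assume that $n$ is a multiple of $4$. Let $\pi_0=\binom{n/2}{n/4}2^{-n/2}=\Theta(1/\sqrt n)$. Choose a uniformly random set $\bs M\subseteq[n]$ of size $n/2$, and let $\bs A=[n]\setminus\bs M$. For each $z\in\{0,1\}^{\bs M}$ of Hamming weight $|z|=n/4$, choose an independent uniform bit $\bs b_z$. The points with $x_{\bs M}=z$ form an \emph{action subcube}. Let $s(x)=|x_{\bs A}|-n/4$.

Both $\bs f^+$ and $\bs f^-$ equal $1$ when $|x_{\bs M}|>n/4$ and $0$ when $|x_{\bs M}|<n/4$. On the action subcube indexed by $z$,
\[
\bs f^+(x)=\begin{cases}\bs b_z&\text{if }s(x)>k,\\|s(x)|\bmod2&\text{if }|s(x)|\le k,\\\bs b_z&\text{if }s(x)<-k,\end{cases}
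\qquad
\bs f^-(x)=\begin{cases}\bs b_z&\text{if }s(x)>k,\\|s(x)|\bmod2&\text{if }|s(x)|\le k,\\1-\bs b_z&\text{if }s(x)<-k.\end{cases}
\]
The \emph{band} $|s(x)|\le k$ occupies at most a $(2k+1)\pi_0$ fraction of each action subcube.

\begin{lemma}\label{lem:distances}
Let $1\le k\le c\sqrt n$ for a small enough constant $c$.
\begin{enumerate}
\item Both $\bs f^+$ and $\bs f^-$ are always $\Omega(1/n)$-far from unate.
\item The distance from $\bs f^+$ to monotonicity is always $O(k/n)$.
\item With probability $1-o(1)$, the function $\bs f^-$ is $\Omega(1/\sqrt n)$-far from unate.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i\in\bs A$. Inside the action subcubes, the value falls on every $i$-edge from $s=-1$ to $s=0$, and it rises on every $i$-edge from $s=0$ to $s=1$. Each family consists of $2^n\pi_0^2/2$ disjoint edges. A unate function must disagree with ours on every edge of one family, which proves part~1.

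Replacing the values in each band by $\bs b_z$ makes $\bs f^+$ monotone and changes at most a $(2k+1)\pi_0^2$ fraction of its values. This proves part~2.

For part~3, with probability $1-o(1)$, each of $0$ and $1$ is the value of at least a third of the bits $\bs b_z$. Assume this, and let $u$ be unate. There is a set $I\subseteq\bs A$ of size $n/4$ such that $u$ is nondecreasing in all variables of $I$, or nonincreasing in all of them. Let $\chi=\sum_{i\in I}(2x_i-1)$ and $\theta=\one[s>0]$. On any one action subcube, $\E[\chi]=0$, $\E[\chi^2]=n/4$, and $\E[\theta\chi]=n\pi_0/8$.

In the nondecreasing case, consider a subcube with $\bs b_z=0$. There $\E[u\chi]\ge0$, so $\E[(u-(1-\theta))\chi]\ge n\pi_0/8$. By the Cauchy--Schwarz inequality, $u$ and $1-\theta$ differ on at least an $n\pi_0^2/16=\Omega(1)$ fraction of the subcube. Outside the band, $\bs f^-=1-\theta$. So, for small $c$, the functions $u$ and $\bs f^-$ also differ on an $\Omega(1)$ fraction of the subcube. These subcubes have total measure at least $\pi_0/3$. The nonincreasing case is symmetric, with $\bs b_z=1$ and $\theta$ in place of $1-\theta$.
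\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Monotone functions are unate, so Lemma~\ref{lem:distances} applies to both distances. For small $c$, all our functions satisfy the promise with $\alpha=c/n$, and a $(c\sqrt n/k)$-approximation algorithm distinguishes $\bs f^+$ from $\bs f^-$ with advantage at least $1/3-o(1)$.

Fix a set of at most $2^k$ queries. Call $\bs M$ \emph{bad} if two queries lie in the same action subcube on opposite sides of the band. Such queries differ in at least $2k+2$ coordinates, all outside $\bs M$. For a fixed pair, this has probability at most $2^{-2k-2}$. Thus $\bs M$ is bad with probability at most $1/8$.

If $\bs M$ is not bad, complement $\bs b_z$ for every action subcube that has a query below the band. This preserves the distribution of the bits and turns the answers of $\bs f^+$ into those of $\bs f^-$. Hence the two distributions of answers are at statistical distance at most $1/8$. Averaging over the random choices of the algorithm, its advantage is at most $1/8$, a contradiction.
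\end{proof}

\section{From Monotonicity to Unateness}\label{sec:unate}

Let $f_r(x)=f(x\oplus r)$. The distance from $f$ to unateness is $\min_r\eps_{f_r}$. We show that one set of queries serves all $2^n$ choices of $r$.

\begin{proof}[Proof of Theorem~\ref{thm:unate}]
A run of either algorithm from Section~\ref{sec:alg} is specified by the samples $\bs x_j$ and by a seed for $\Smooth$ at each point $y$. Given a run on $f$, define a run on $f_r$ that uses the samples $\bs x_j\oplus r$, and that uses at $y\oplus r$ the seed assigned to $y$. This run has the correct distribution. By part~1 of Lemma~\ref{lem:key}, it queries $f_r$ exactly at the points $v\oplus r$, where $v$ is a query of the original run. Since $f_r(v\oplus r)=f(v)$, no new queries are needed.

Perform $O(n)$ independent runs, and let $\hat\eps_r$ be the median of the resulting estimates for $f_r$. In the setting of Theorem~\ref{thm:main}, every $f_r$ satisfies the promise, because $f$ is $\alpha$-far from unate. By Hoeffding's inequality and a union bound, with probability at least $2/3$, all $2^n$ medians satisfy their guarantees. In both theorems, the lower and upper bounds on the estimate are nondecreasing functions of the true distance. Hence $\min_r\hat\eps_r$ satisfies the same bounds with respect to $\min_r\eps_{f_r}$. The tolerant tester follows as in Corollary~\ref{cor:tolerant}.
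\end{proof}

This reduction is efficient in queries only, since it enumerates all $r$. For monotonicity, the number of arithmetic operations performed by our algorithms obeys the same bounds as the number of queries.

\begin{thebibliography}{99}\small

\bibitem{BT09} A.~Beck and M.~Teboulle. A fast iterative shrinkage-thresholding algorithm for linear inverse problems. \emph{SIAM J. Imaging Sci.}, 2009.

\bibitem{BJK20} C.~Beck, A.~Jentzen, and T.~Kruse. Nonlinear Monte Carlo methods with polynomial runtime for high-dimensional iterated nested expectations. arXiv:2009.13989.

\bibitem{BL08} L.~Ben Efraim and F.~Lust-Piquard. Poincar\'e type inequalities on the discrete cube and in the CAR algebra. \emph{Probab. Theory Related Fields}, 2008.

\bibitem{BCS23} H.~Black, D.~Chakrabarty, and C.~Seshadhri. Directed isoperimetric theorems for Boolean functions on the hypergrid and an $\widetilde O(n\sqrt d)$ monotonicity tester. \emph{STOC}, 2023. arXiv:2211.05281.

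\bibitem{BKR24} H.~Black, I.~Kalemaj, and S.~Raskhodnikova. Isoperimetric inequalities for real-valued functions with applications to monotonicity testing. arXiv:2011.09441.

\bibitem{BCOST15} E.~Blais, C.~Canonne, I.~Oliveira, R.~Servedio, and L.-Y.~Tan. Learning circuits with few negations. \emph{RANDOM}, 2015.

\bibitem{BT96} N.~Bshouty and C.~Tamon. On the Fourier spectrum of monotone functions. \emph{J. ACM}, 1996.

\bibitem{CCRSW25} D.~Chakrabarty, X.~Chen, S.~Ristic, C.~Seshadhri, and E.~Waingarten. Monotonicity testing of high-dimensional distributions with subcube conditioning. arXiv:2502.16355.

\bibitem{CCCPS25} M.~Chen, X.~Chen, H.~Cui, W.~Pires, and J.~Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558.

\bibitem{CDLNS24} X.~Chen, A.~De, Y.~Li, S.~Nadimpalli, and R.~Servedio. Mildly exponential lower bounds on tolerant testers for monotonicity, unateness, and juntas. \emph{SODA}, 2024. arXiv:2309.12513.

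\bibitem{DGLRRS99} Y.~Dodis, O.~Goldreich, E.~Lehman, S.~Raskhodnikova, D.~Ron, and A.~Samorodnitsky. Improved testing algorithms for monotonicity. \emph{RANDOM}, 1999.

\bibitem{FR10} S.~Fattal and D.~Ron. Approximating the distance to monotonicity in high dimensions. \emph{ACM Trans. Algorithms}, 2010.

\bibitem{FF25} Y.~Fei and R.~Ferreira Pinto Jr. On the spectral expansion of monotone subsets of the hypercube. arXiv:2505.02685.

\bibitem{Fer24} R.~Ferreira Pinto Jr. Directed isoperimetry and monotonicity testing: A dynamical approach. \emph{FOCS}, 2024. arXiv:2404.17882.

\bibitem{Gil08} M.~Giles. Multilevel Monte Carlo path simulation. \emph{Oper. Res.}, 2008.

\bibitem{GGLRS00} O.~Goldreich, S.~Goldwasser, E.~Lehman, D.~Ron, and A.~Samorodnitsky. Testing monotonicity. \emph{Combinatorica}, 2000.

\bibitem{IHV20} P.~Ivanisvili, R.~van Handel, and A.~Volberg. Rademacher type and Enflo type coincide. \emph{Ann. of Math.}, 2020.

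\bibitem{KKMS08} A.~Kalai, A.~Klivans, Y.~Mansour, and R.~Servedio. Agnostically learning halfspaces. \emph{SIAM J. Comput.}, 2008.

\bibitem{KMS18} S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM J. Comput.}, 2018.

\bibitem{LRV22} J.~Lange, R.~Rubinfeld, and A.~Vasilyan. Properly learning monotone functions via local correction. \emph{FOCS}, 2022.

\bibitem{LV23} J.~Lange and A.~Vasilyan. Agnostic proper learning of monotone functions: beyond the black-box correction barrier. \emph{FOCS}, 2023. arXiv:2304.02700.

\bibitem{NP24} S.~Nadimpalli and S.~Patel. Optimal non-adaptive tolerant junta testing via local estimators. \emph{STOC}, 2024.

\bibitem{Nes83} Y.~Nesterov. A method of solving a convex programming problem with convergence rate $O(1/k^2)$. \emph{Soviet Math. Dokl.}, 1983.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

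\bibitem{PRW22} R.~K.~S.~Pallavoor, S.~Raskhodnikova, and E.~Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{Random Structures Algorithms}, 2022. arXiv:1911.06924.

\bibitem{PRR06} M.~Parnas, D.~Ron, and R.~Rubinfeld. Tolerant property testing and distance approximation. \emph{J. Comput. System Sci.}, 2006.

\bibitem{SW23} Y.~Syed and G.~Wang. Optimal randomized multilevel Monte Carlo for repeatedly nested expectations. \emph{ICML}, 2023. arXiv:2301.04095.

\end{thebibliography}
\end{document}
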